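\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newtheorem{prop}{Proposition}[section]
\newtheorem{LM}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hc}{\widehat{\mathbb H}}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\V}{\mathcal V}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\ii}{\mathbf i}
\newcommand{\ep}{\epsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\title{\textbf{Distinction of irreducible representations by a Galois involution}}
\author{Claude}
\date{Autonomous unpublished manuscript}

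\begin{document}
\maketitle

\begin{abstract}
For a quadratic extension $K/F$ of $p$-adic fields, we give a necessary and sufficient condition for an arbitrary irreducible representation of $GL(n,K)$ to be distinguished by $GL(n,F)$: an explicit linear system must have a nonzero solution in a simple module over the graded Hecke algebra. We deduce that the Zelevinsky involution preserves distinction up to an explicit quadratic twist. We also turn the condition into a combinatorial rule for a class of multisegments which contains all regular ones.
\end{abstract}

\section*{Introduction}

Throughout, $K/F$ is a quadratic extension of $p$-adic fields, $\sigma$ is its Galois involution, and $\eta$ is the associated quadratic character of $F^*$. We put $G_n=GL(n,K)$ and $H_n=GL(n,F)$. A smooth representation $\pi$ of $G_n$ is distinguished (resp. $\eta$-distinguished) if $\Hom_{H_n}(\pi,1)$ (resp. $\Hom_{H_n}(\pi,\eta\circ\det)$) is nonzero. Write $\pi^*=(\pi^\vee)^\sigma$. If $\pi$ is irreducible and distinguished, then $\pi\simeq\pi^*$ and the invariant form is unique up to a scalar \cite{F}.

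Matringe proved in \cite{M1} that $\Delta^\sigma\times\Delta^\vee$ is distinguished when $\Delta$ is quasi-square-integrable. By the work of Blanc and Delorme \cite{BD}, the same holds for any irreducible $\Delta$. Distinction has since been determined for generic representations \cite{M2}, unitary representations \cite{M3}, ladder representations \cite{G}, and products of mutually unlinked proper ladders \cite{GMM}. In general the difficulty is to decide whether a form on a standard module descends to the Langlands quotient. The aim of this paper is to give a criterion valid for every irreducible representation. To our knowledge none was available.

The problem reduces (Section \ref{not}) to representations supported on a line $\{\rho\nu^i,\ i\in I\}$, where $\rho\simeq\rho^*$ is cuspidal, $\nu=|\det|_K$, and $I$ is $\Z$ or $\frac12+\Z$. They are the Langlands quotients $L(\m)$, for $\m$ a multiset of segments $[a,b]\subset I$. We have $L(\m)^*=L(\m^*)$, where $[a,b]^*=[-b,-a]$. A segment or multisegment is \emph{symmetric} if it is fixed by $*$. The \emph{sign} $\ep$ of the line is $1$ if the square-integrable representation attached to the shortest symmetric segment is distinguished, and $-1$ otherwise.

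If $I=\Z$, let $\m^\uparrow$ be the multisegment in $\frac12+\Z$ obtained by replacing $i>0$ by $i+\frac12$, $i<0$ by $i-\frac12$, and $0$ by the two points $\pm\frac12$. If $I=\frac12+\Z$, let $\m^\uparrow=\m$. Finally, $V(\m)$ is the simple module attached to $\m$ over the graded Hecke algebra, whose generators are denoted by $s_k$ and $x_k$.

\begin{main}\label{A}
Let $\m$ be a symmetric multisegment on a line of sign $\ep$, and let $2m$ be the sum of the lengths of the segments of $\m^\uparrow$. Then $L(\m)$ is distinguished if and only if $V(\m^\uparrow)$ contains a vector $v\neq0$ such that
\begin{equation}\tag{$E_\ep$}
(x_k+x_{2m+1-k})v=0\quad(k\le m),\qquad s_kv=s_{2m-k}v\quad(k<m),\qquad s_mv=\ep v .
\end{equation}
\end{main}

So distinction depends only on $\m$ and $\ep$, and not otherwise on $\rho$ or $K/F$. Denote the Zelevinsky involution by $\m\mapsto\m^t$. It is computed by the algorithm of \cite{MW}.

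\begin{main}\label{B}
If $I=\Z$, then $L(\m)$ is distinguished if and only if $L(\m^t)$ is distinguished. If $I=\frac12+\Z$, then $L(\m)$ is distinguished if and only if $L(\m^t)$ is $\eta$-distinguished.
\end{main}

Call a segment \emph{central} if it contains $0$, $\frac12$ or $-\frac12$.

\begin{main}\label{C}
Let $\m$ be symmetric. Put $\tilde\m=\m^\uparrow$ if $\ep=-1$, and $\tilde\m=(\m^\uparrow)^t$ if $\ep=1$.
\begin{enumerate}
\item If $L(\m)$ is distinguished, every symmetric segment has even multiplicity in $\tilde\m$.
\item If $\tilde\m$ contains no symmetric segment, then $L(\m)$ is distinguished.
\item If the central segments of $\m$ have pairwise distinct ends, then $L(\m)$ is distinguished if and only if $\tilde\m$ contains no symmetric segment.
\end{enumerate}
\end{main}

The third part covers all regular multisegments (those with distinct beginnings and distinct ends), of which ladders are a special case. The second part shows that $L(\m)$ is distinguished or $\eta$-distinguished whenever $\m$ is symmetric and contains no symmetric segment. This is Jacquet's conjecture for these representations. It was proved for ladders in \cite{G}, and it fails for general $\m$ by \cite{GMM}.

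Section \ref{not} fixes notations and recalls the geometric lemma. Section \ref{lat} constructs two explicit modules $M_{\pm}$ over the completed Hecke algebra. Section \ref{padic} identifies them with the modules attached to $C_c^\infty(G_n/H_n)$, and Section \ref{geo} realizes them in equivariant homology. Theorems \ref{A} and \ref{B} are proved in Section \ref{proofs}, and Theorem \ref{C} in Section \ref{comb}.

The closest work in method is that of Shtotland \cite{Sh} on the Iwahori block of $GL_{2n}/Sp_{2n}$, motivated by \cite{BZSV}. He constructs a geometric model for that pair and obtains a criterion of the same shape as our formula (\ref{top}). Section \ref{geo} also borrows isotropic quiver flags from \cite{En,VV2}, the weak order from \cite{RS}, and parity arguments from \cite{Ka}. Contraction of an edge was used for quiver Hecke algebras in \cite{Ma}.

We end by saying what is not done. When $\tilde\m$ contains symmetric segments, all with even multiplicity, and the third part of Theorem \ref{C} does not apply, Theorem \ref{A} decides distinction by linear algebra, but we have no rule which can be read off from $\m$. Both answers occur in this case (see the end of Section \ref{comb}).

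\section{Notations}\label{not}

We write $St[a,b]$ for the quasi-square-integrable representation attached to $[a,b]$. The \emph{content} of $\m$ is the multiset of the points of its segments, and the \emph{length} of $\m$ is the cardinality of its content. A square-integrable $\Delta\simeq\Delta^*$ is either distinguished or $\eta$-distinguished, and not both \cite{K,AKT}. Hence twisting by a character of $K^*$ extending $\eta$ changes the sign of a line, and both signs occur for each $I$.

The graded Hecke algebra $\HH_n$ is generated by the group $S_n$, with simple reflections $s_k$, and by $\C[x_1,\dots,x_n]$. The relations are $s_kx_k=x_{k+1}s_k+1$ and $s_kx_j=x_js_k$ for $j\ne k,k+1$. A \emph{weight} is a joint generalized eigenvalue of the $x_k$. To $[a,b]$ we attach the character of $\HH_{b-a+1}$ which is trivial on the symmetric group and has weight $(b,b-1,\dots,a)$. Order the segments of $\m$ by increasing midpoint, and induce the tensor product of their characters to $\HH_n$. The result has a unique simple quotient, which is $V(\m)$. The automorphism
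$$\iota:\ x_k\mapsto x_{n+1-k},\quad s_k\mapsto -s_{n-k}$$
reverses weights, and it carries $V(\m)$ to $V(\m^t)$.

Put $\mathcal S_n=C_c^\infty(G_n/H_n)$. An irreducible representation is distinguished if and only if it is a quotient of $\mathcal S_n$. Let $\mathcal R_n$ be $C_c^\infty(G_n)$, with $G_n\times G_n$ acting through $x\mapsto gx\sigma(h)^{-1}$. We use the following two facts.

\medskip\noindent
(G1) The orbits on $G_n/H_n$ of the standard parabolic subgroup of type $(n_1,\dots,n_t)$ are indexed by the symmetric matrices $(n_{ij})$ of non-negative integers with row sums $n_i$. They filter the normalized Jacquet module of $\mathcal S_n$. The subquotient attached to $(n_{ij})$ is parabolically induced from the representation $\bigotimes_i\mathcal S_{n_{ii}}\otimes\bigotimes_{i<j}\mathcal R_{n_{ij}}$ of $\prod_{i,j}G_{n_{ij}}$, the blocks being ordered lexicographically. The open orbit gives a submodule, the \emph{open piece}, and the closed orbit gives the quotient $\bigotimes_i\mathcal S_{n_i}$.

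This is the geometric lemma in dual form. The coinvariants of the functions on an orbit are compactly induced from the image of the stabilizer in the Levi subgroup, and the modulus characters cancel. See \cite{JLR,M2,O}, and \cite[Section 4]{M1} for $t=2$.

\medskip\noindent
(G2) A morphism out of a parabolically induced representation is zero if it vanishes on the part of the opposite Jacquet module given by the big cell. This is Bernstein's second adjointness.

\medskip
Let $\pi_1,\pi_2$ be irreducible. Suppose there is no irreducible representation $\tau$ of any $G_k$, $k>0$, such that the Jacquet modules of $\pi_1$ and $\pi_2$ have subquotients $\pi'\otimes\tau$ and $\tau^*\otimes\pi''$ respectively. Then only the closed orbit contributes to $\pi_1\times\pi_2$, which is therefore distinguished if and only if $\pi_1$ and $\pi_2$ are. We draw two consequences.

First, write an irreducible $\pi$ as the product of its components on the various cuspidal lines. Since $\tau\times\tau^*$ is always distinguished \cite{BD,G}, $\pi$ is distinguished if and only if $\pi\simeq\pi^*$ and its components on the $*$-stable lines are distinguished. These are the lines of the introduction.

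Second, suppose $\ep=1$, and let $\Lambda=[-l,l]$ with $l$ larger than the absolute values of all points of $\m$. Then $L(\m+\Lambda)=L(\m)\times St\,\Lambda$ by \cite{Z}. The representation $St\,\Lambda$ is distinguished, and so is its Zelevinsky dual when $I=\Z$ \cite{M3,G}. Their weights start with $\pm l$, so we obtain the following.

\begin{LM}\label{long}
With these hypotheses, $L(\m)$ is distinguished if and only if $L(\m+\Lambda)$ is. If $I=\Z$, then $L(\m^t)$ is distinguished if and only if $L((\m+\Lambda)^t)$ is.
\end{LM}

\section{Some modules over the graded Hecke algebra}\label{lat}

Let $n=2m$, and let $\beta=-\beta$ be a multiset of $n$ elements of $I$. Put $\A=\prod_\ii\C[[x_1-i_1,\dots,x_n-i_n]]$, where $\ii$ runs through the orderings of $\beta$, and $Z=\A^{S_n}$. We write $r_w$ for the permutation action of $w\in S_n$ on $\A$, and $r_k=r_{s_k}$. The completion $\Hc$ of $\HH_n$ at $\beta$ has centre $Z$. It acts faithfully on $\A$, with
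$$D_k:=1-s_k=c(x_k-x_{k+1})(1-r_k),\qquad c(t)=\frac{t-1}{t}.$$

For an involution $\tau\in S_n$, let $\A^\tau$ be the quotient of $\A$ by all the $x_k+x_{\tau(k)}$. It is a product of power series rings, its \emph{local factors}, in as many variables as $\tau$ has $2$-cycles. They are indexed by the $\ii$ such that $i_{\tau(k)}=-i_k$ for all $k$.

For the longest element $w_0$ we write $\A^\circ=\A^{w_0}$, with coordinates $z_j=x_j=-x_{n+1-j}$ for $j\le m$. The centralizer $W$ of $w_0$ acts on the $z_j$ by signed permutations. Its simple reflections are $w_k=s_ks_{n-k}$ for $k<m$, and $w_m=s_m$. The ring $Z$ maps onto the domain $(\A^\circ)^W$. Let $\q$ be the kernel of this map, and $\kappa$ the fraction field of $Z/\q$.

The elements $x_k-x_l$ and $x_k-x_l-1$, for $k\neq l$, are invertible in $\A_\q$. Hence $\Hc_\q=\A_\q\rtimes S_n$ is a matrix algebra of degree $n!$ over $Z_\q$, with simple module $\V=\A\otimes_Z\kappa$. The total ring of fractions $\mathcal K$ of $\A^\circ$ is a direct factor of $\V$. We write $[p]$ for $p\in\mathcal K$ regarded as a vector of $\V$, so that $\V=\bigoplus_{w\in S_n/W}r_w[\mathcal K]$. For $k<m$ and $\alpha=z_k-z_{k+1}$, we have
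\begin{equation}\label{form}
\begin{gathered}
D_k[p]=[c(\alpha)p]-r_k[c(-\alpha)p],\qquad D_{n-k}[p]=[c(\alpha)p]-r_k[c(\alpha)w_k(p)],\\
D_m[p]=[c(2z_m)(p-w_m(p))].
\end{gathered}
\end{equation}
Put $\phi_+(z)=z$, $\phi_-(z)=2z-1$, and
$$f_0=\prod_{j<k\le m}c(z_j-z_k)c(z_j+z_k),\qquad f_\ep=f_0\prod_{j\le m}\phi_\ep(z_j),\qquad M_\ep=\Hc[f_\ep]\subset\V .$$
The functions $f=f_0,f_\pm$ satisfy $c(\alpha)w_k(f)=c(-\alpha)f$ for $k<m$, and $f_0$ is fixed by $w_m$.

We say that an $\Hc$-module is \emph{of type $\ep$} if it has a filtration by $\A$-submodules whose subquotients are the local factors of the $\A^\tau$, each occurring once. Here $\tau$ runs through all involutions if $\ep=1$, and through those without fixed point if $\ep=-1$. When $I=\frac12+\Z$ the two types coincide.

\begin{LM}\label{tf}
If $M$ is of type $\ep$, then $M_\q\simeq\V$ and the map $M\to M_\q$ is injective.
\end{LM}

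\begin{proof}
If $\tau$ has a fixed point, then $\A^\tau_\q=0$. For each of the $n!/|W|$ other involutions, $\A^\tau_\q$ has length $|W|$ over $Z_\q$. So $M_\q$ has length $n!$, and is isomorphic to $\V$.

Suppose that the kernel $T$ of $M\to M_\q$ is nonzero, and let $\p\subset\A$ be a minimal prime of its support. It is an associated prime of $M$, so it defines a local factor of some $\A^\tau$. As $T_\q=0$, this $\tau$ has a fixed point, hence at least two. Distinct local factors have distinct primes, so $T_\p$ has length one.

Put $\gamma=x_k-x_{k+1}$. The element $\gamma s_k-1=(\gamma-1)r_k$ has square $1-\gamma^2$. If exactly one of $k,k+1$ is fixed by $\tau$, this square is not in $\p$, and the element identifies $T_\p$ with $T_{r_k\p}$. Repeating this, we may assume that $\tau$ fixes both $k$ and $k+1$. Then $r_k\p=\p$, so $s_k$ acts on $T_\p$, while $\gamma\in\p$ acts by zero. This contradicts the relation $s_k\gamma+\gamma s_k=2$.
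\end{proof}

Let $N_\ep$ be the $\HH_n$-module with one generator $v_\ep$ and the relations $(E_\ep)$. These relations say that $v_\ep$ is killed by the $x_k+x_{n+1-k}$, and that $W$ acts on it trivially if $\ep=1$, and by the signature of $S_n$ if $\ep=-1$.

\begin{prop}\label{pres}
The maps $v_+\mapsto[f_0]$ and $v_-\mapsto[f_-]$ define embeddings of the completions $\widehat N_\pm$ in $\V$.
\end{prop}

\begin{proof}
By (\ref{form}), the vectors $[f_0]$ and $[f_-]$ satisfy $(E_+)$ and $(E_-)$ respectively. Filter $\HH_n$ by the degree in the $x_k$. The graded module associated with $N_\ep$ is a quotient of $\C[S_n]\otimes_W\C[z]$, where $W$ acts on $\C[z]$ with a twist by a character. This module is generated by $n!$ homogeneous elements over the symmetric polynomials. Moreover $\q$ kills $v_\ep$. So $\widehat N_\ep$ is generated by $n!$ elements over the domain $Z/\q$. Its image in $\V$ has rank $n!$, so the map is injective.
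\end{proof}

\begin{cor}\label{dual}
If $I=\frac12+\Z$, then $M_\ep\simeq\widehat N_\ep$, and twisting by $\iota$ exchanges $M_+$ and $M_-$. If $I=\Z$, twisting by $\iota$ preserves the isomorphism classes of $M_+$ and of $M_-$.
\end{cor}

\begin{proof}
Twisting by $\iota$ exchanges $(N_+,v_+)$ and $(N_-,v_-)$. In the first case the $z_j$ are units of $\A^\circ$, and the claim follows. In the second case the $2z_j-1$ are units. So, for either sign, $M_-\simeq\widehat N_\pm$ and $M_+\simeq\Hc x_1\cdots x_mv_\pm$. It remains to note that $\iota(x_1\cdots x_m)v_\pm=(-1)^mx_1\cdots x_mv_\pm$.
\end{proof}

\section{The Hecke module of $C_c^\infty(G_n/H_n)$}\label{padic}

Fix a line of sign $\ep$, with $\rho$ a representation of $G_r$. We recall the following from \cite{BK,He,Ro}. There is an equivalence $\Phi$ from the Bernstein block of $\rho^{\otimes n}$ in $G_{rn}$ to the modules over the affine Hecke algebra $\mathcal H_n$ of $GL(n)$, for a parameter $q>1$, and likewise for Levi subgroups. It turns Jacquet functors into restrictions, and sends $\rho\nu^s$ to the character $X=q^s$ of $\mathcal H_1=\C[X^{\pm1}]$. We extend $\Phi$ by zero on the other blocks.

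The algebra $\mathcal H_n$ is generated by the $X_k^{\pm1}$ and the operators $\frac{X_k-qX_{k+1}}{X_k-X_{k+1}}(1-r_k)$. If $X_k=q^{x_k}$, these are the $D_k$ up to units of $\A$. So the completion of $\mathcal H_n$ at $q^\beta$ is $\Hc$ (cf. \cite{L1}), and $L(\m)$ corresponds to $V(\m)$.

Let $\M_n=\Phi(\mathcal S_{rn})$, and let $\widehat\M$ be its completion at a symmetric content $\beta$ of cardinality $n$. If $\m$ has content $\beta$, then $L(\m)$ is distinguished if and only if $V(\m)$ is a quotient of $\widehat\M$.

\begin{prop}\label{ident}
If $n$ is even, then $\widehat\M\simeq M_\ep$. If $n$ is odd and $\ep=-1$, then $\widehat\M=0$.
\end{prop}

\begin{proof}
We count the blocks of parabolic subgroups in multiples of $r$.

\medskip\noindent
\emph{Step 1: the filtration.} Apply (G1) to the type $(1,\dots,1)$. The functor $\Phi$ kills every subquotient which is induced from a smaller Levi subgroup, and the remaining ones are indexed by the involutions $\tau\in S_n$.

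A $2$-cycle $(k,l)$ contributes $\Phi(\mathcal R_r)=\C[X_k^{\pm1},X_l^{\pm1}]/(X_kX_l-1)$, because $(\rho\nu^s)^*=\rho\nu^{-s}$. A fixed point contributes $\M_1$. A uniformizer of $F$ acts trivially on $\mathcal S_r$, and it acts on the block by a nonconstant monomial in $X$. So $\M_1$ is semisimple. By multiplicity one, it is the sum of the characters attached to the distinguished unramified twists of $\rho$. Among the $\rho\nu^i$ with $i\in I$, only $\rho$ can be distinguished.

This proves the second assertion, since for $n$ odd we have $I=\Z$ and every involution has a fixed point. From now on $n=2m$, and we have shown that $\widehat\M$ is of type $\ep$. By Lemma \ref{tf} we regard it as a submodule of $\V$. The open piece of $\M_n$ is free of rank one over $\C[X_1^{\pm1},\dots,X_m^{\pm1}]$. Let $v$ be its generator $1\otimes\dots\otimes1$. In $\V$ we have $v=[p]$ with $p\in\mathcal K^\times$.

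\medskip\noindent
\emph{Step 2: $v$ generates $\widehat\M$.} By Nakayama's lemma, it is enough to show that a morphism from $\M_n$ to a finite dimensional module $V$ with weights in $I^n$ is zero if it kills $v$. We use induction on $m$, and we may assume that $V$ is simple and the morphism is onto.

The open piece of type $(1,n-2,1)$ is $\Phi(\mathcal R_r)\otimes\M_{n-2}$, and it is killed by the induction hypothesis. The open piece of type $(1,n-1)$ is parabolically induced, and its big cell gives the preceding piece. So it is killed too, by (G2). Therefore $V$ is a quotient of $\M_1\otimes\M_{n-1}$ over $\mathcal H_1\otimes\mathcal H_{n-1}$.

It follows that $x_1=0$ on $V$, and that $V$ has a simple $\mathcal H_{n-1}$-quotient $V'$ which corresponds to a distinguished representation. Both $V$ and $V'$ are fixed by $*$, so their sets of weights are stable under reversal followed by negation. The weights of $V$ start with $0$, hence end with $0$. So the weights of $V'$ end with $0$, hence start with $0$. Thus $V$ has a weight starting with $(0,0)$. On the corresponding generalized eigenspace of $(x_1,x_2)$, which is stable under $s_1$, we get $x_2s_1=s_1x_1-1=-1$. This is absurd, as $x_2$ is nilpotent there.

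\medskip
Write $p=gf_\ep$. In the next two steps we prove that, for $1\le k\le m$,
\begin{equation}\label{unit}
w_k(g)/g\ \text{ is a unit of $\A^\circ$, with value $1$ at every point $\ii$ fixed by $w_k$.}
\end{equation}

\noindent
\emph{Step 3: the case $k<m$.} The open piece of type $(m,m)$ is $\Phi(\mathcal R_{rm})$. The Jacquet module of $\mathcal R_{rm}$ in the second variable is parabolically induced in the first variable. So, by (G2), $\Phi(\mathcal R_{rm})$ is generated by $v$ under the $X_j^{\pm1}$ and the first factor $\mathcal H_m$. Hence
$$D_{n-k}v=\sum_{w\in S_m}D_w[a_wp],\qquad a_w\in\A^\circ,$$
where $D_w$ is a product along a reduced word of $w$. The summands $r_w[\mathcal K]$ of $\V$, for $w\in S_m$, are distinct, and $D_w$ is triangular for the Bruhat order with invertible leading coefficient. Only $w=1$ and $w=s_k$ can therefore occur. Writing $a=a_{s_k}$ and comparing the two sides with (\ref{form}), we find
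$$a=w_k(g)/g,\qquad a_1=c(\alpha)(1-a).$$
The first equality gives $a\,w_k(a)=1$, so $a$ is a unit. As $a_1$ has no pole, the second gives $a=1$ where $\alpha=0$.

\medskip\noindent
\emph{Step 4: the case $k=m$.} The open piece of type $(1,\dots,1,2,1,\dots,1)$ is $\C[X_1^{\pm1},\dots,X_{m-1}^{\pm1}]\otimes\M_2$, and it contains $v$. By (\ref{form}), the ratio $w_m(p)/p$ is determined by the linear relation between $v$ and $D_mv$. It can thus be computed in $\M_2$. So we assume $n=2$ and $\beta=\{b,-b\}$ with $b\geq0$, and we show that $p\in\phi_\ep\,\kappa^\times(\A^\circ)^\times$, which implies (\ref{unit}).

If $b>0$, then $\widehat\M=\A^\circ v$, so $c(2z)p(-z)/p(z)$ has no pole. Let $e$ be the order of $p$ at $b$ minus its order at $-b$. Then $e=0$ if $b\ne\frac12$, and $e\in\{0,1\}$ if $b=\frac12$. In the latter case $\widehat\M$ is isomorphic to $\widehat N_+$ if $e=0$, and to $\widehat N_-$ if $e=1$. The character $V([-\frac12,\frac12])$ is a quotient of $N_+$ and not of $N_-$. So $e=0$ exactly when $\ep=1$, as required.

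If $b=0$, then $\widehat\M=[z^j\C[[z]]]$ for some $j$, which is even because this space is stable under $D_1$. By Step 1, $\widehat\M/\A^\circ v$ has length $1$ if $\ep=1$, and is zero otherwise. So the order of $p$ is odd exactly when $\ep=1$, as required.

\medskip\noindent
\emph{Step 5.} By (\ref{unit}), the cocycle $w\mapsto w(g)/g$ on $W$ takes its values in $(\A^\circ)^\times$. The group $W$ permutes the local factors of $\A^\circ$ transitively. Take the one indexed by the decreasing ordering $\ii$. Its stabilizer $W_\ii$ is generated by simple reflections, so the cocycle has value $1$ at $\ii$ on all of $W_\ii$. On this factor, $\sum_{w\in W_\ii}w(g)$ is therefore $g$ times a unit. It extends uniquely to a $W$-invariant element $g_0\in\kappa^\times$, and $g/g_0$ is a unit on every factor. By Step 2, $\widehat\M=g_0\Hc[f_\ep]\simeq M_\ep$.
\end{proof}

\section{A geometric model}\label{geo}

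We keep $n=2m$ and $\beta=-\beta$. Let $Y=\bigoplus_{i\in I}Y_i$ be a graded complex vector space, with $\dim Y_i$ the multiplicity of $i$ in $\beta$. Let $\Gamma=\prod GL(Y_i)$, and let $E$ be the space of endomorphisms of $Y$ of degree $1$. The $\Gamma$-orbits $\OO_\m$ in $E$ are indexed by the multisegments of content $\beta$, and their stabilizers are connected. We denote by $IC_\m$ the corresponding simple perverse sheaves.

Let $\mathcal B_\ii$ be the variety of complete graded flags $(Y^k)$ such that $Y^k/Y^{k-1}$ has degree $i_k$. Let $\tilde E_\ii$ be the vector bundle over it formed by the $u\in E$ with $uY^k\subset Y^{k-1}$. Put $\tilde E=\bigsqcup\tilde E_\ii$, with projection $\varpi:\tilde E\to E$. We recall the following from \cite{VV1}, \cite[8.6]{CG}, \cite{Ka} and \cite{L2}.

The algebra $\Ext^*_\Gamma(\varpi_*\C,\varpi_*\C)$ acts faithfully on $H_\Gamma^*(\tilde E)=\bigoplus_\ii\C[y_1,\dots,y_n]$. It is generated by the idempotents, the Chern classes $y_k$, and the convolutions $\psi_k$ which modify $Y^k$. On the summand $\ii$, up to sign, $\psi_k$ is the divided difference if $i_k=i_{k+1}$, is $(y_k-y_{k+1})r_k$ if $i_{k+1}=i_k+1$, and is $r_k$ otherwise. With $y_k=x_k-i_k$, the completion of this algebra is therefore $\Hc$. The complex $\varpi_*\C$ is a sum of shifts of the $IC_\m$, and the multiplicity space of $IC_\m$ is $V(\m)$. Finally, the stalks and costalks of $IC_\m$ vanish in degrees not congruent to $\dim\OO_\m$ modulo $2$.

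Choose a nondegenerate $\ep$-symmetric form on $Y$ which pairs $Y_i$ with $Y_{-i}$. Let $\Gamma^+\subset\Gamma$ be its isometry group, and $E^+\subset E$ the subspace of self-adjoint elements. Call $\m$ \emph{admissible} if it is symmetric and, when $\ep=-1$, its symmetric segments have even multiplicity. Then $\OO_\m^+=\OO_\m\cap E^+$ is a single $\Gamma^+$-orbit if $\m$ is admissible, and is empty otherwise \cite{DW}. Consider the equivariant Borel--Moore homology
$$P=H_*^{\Gamma^+}(\varpi^{-1}E^+)=\Ext^*_{\Gamma^+}(\C_{E^+},\varpi_*\C).$$
Its completion $\widehat P$ is an $\Hc$-module.

\begin{prop}\label{model}
We have $\widehat P\simeq M_\ep$.
\end{prop}

\begin{proof}
The $\Gamma^+$-orbits $Q_{\ii,\tau}$ in $\mathcal B_\ii$ are indexed by the involutions $\tau$ with $i_{\tau(k)}=-i_k$, without fixed point if $\ep=-1$. A flag in $Q_{\ii,\tau}$ has a homogeneous basis in which $e_k$ pairs only with $e_{\tau(k)}$. The orbits in the boundary of $Q_{\ii,\tau}$ have longer involutions.

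The part $\tilde Q_{\ii,\tau}$ of $\varpi^{-1}E^+$ above $Q_{\ii,\tau}$ is a vector bundle. Its fibre consists of the self-adjoint matrices supported on the entries $(j,l)$ such that
\begin{equation}\label{entries}
j<l,\qquad \tau(j)>\tau(l),\qquad i_j=i_l+1.
\end{equation}
The equivariant homology of $\tilde Q_{\ii,\tau}$ is free of rank one over $\C[y]/(y_k+y_{\tau(k)})_k$, and lies in even degrees. So $\widehat P$ is of type $\ep$.

Let $v$ be the sum of the fundamental classes of the closed strata $\tilde Q_{\ii,w_0}$. We show that $v$ generates $P$, by descending induction on the length of $\tau$. If $\tau\neq w_0$, choose $k$ with $\tau(k)<\tau(k+1)$. Put $\tau'=s_k\tau$ if $\tau$ fixes $k$ and $k+1$, and $\tau'=s_k\tau s_k$ otherwise, so that $\tau'$ is longer than $\tau$. Write $Q=Q_{\ii,\tau}$ and $Q'=Q_{s_k\ii,\tau'}$. The image under $\psi_k$ of the class of the closure of $\tilde Q'$ is supported above $\overline Q$. It suffices to check that it restricts to a nonzero multiple of the class of $\tilde Q$.

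If $i_k=i_{k+1}$, then $\psi_k$ is push-forward followed by pull-back along the $\mathbb P^1$-fibration which forgets $Y^k$. The set $\tilde Q\cup\tilde Q'$ is a union of fibres, each of which meets $\tilde Q'$ in one or two points, and the claim follows.

If $i_k\neq i_{k+1}$, we identify $\mathcal B_\ii$ with $\mathcal B_{s_k\ii}$, and $Q$ with $Q'$. When $i_{k+1}\neq i_k+1$, we have $\tilde Q=\tilde Q'$ by (\ref{entries}), and $\psi_k$ is the push-forward along an inclusion. When $i_{k+1}=i_k+1$, $\psi_k$ is the restriction to the hyperplane subbundle where the entry $(k,k+1)$ vanishes. This entry is allowed for $\tau'$, and it is not its own adjoint because $\tau'(k)\neq k+1$. So the hyperplane cuts $\tilde Q'$ transversally, along $\tilde Q$. This proves that $v$ generates.

Push-forward to $\tilde E$ gives an $\Hc$-linear map from $\widehat P$ to $\A\otimes_ZZ/\q\subset\V$. It sends $v$ to $[p]$, where $p$ is the Euler class of the normal bundle of $\tilde Q_{\ii,w_0}$, computed at an isotropic flag. The relevant tangent weights of $\tilde E_\ii$ are, up to sign, $x_k-x_l$ for $k<l$ with $i_k=i_l$, and $x_k-x_l-1$ for $k<l$ with $i_k=i_l+1$. The form matches the pair $(k,l)$ with $(n+1-l,n+1-k)$, and two distinct matched pairs give one normal direction. The pair $(j,n+1-j)$ gives the normal weight $2z_j$ if $i_j=0$ and $\ep=1$, the normal weight $2z_j-1$ if $i_j=\frac12$ and $\ep=-1$, and nothing otherwise. Up to a unit of $\A^\circ$, we thus have
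$$p=\prod_j\phi_\ep(z_j)\prod_{j<k}(z_j^2-z_k^2)(z_j-z_k-1)(z_j+z_k-1)=f_\ep\prod_{j<k}(z_j^2-z_k^2)^2 .$$
The last product lies in $\kappa^\times$. The map is injective by Lemma \ref{tf}, and its image is isomorphic to $M_\ep$.
\end{proof}

Put $d_\ep(\m)=\dim\Hom(M_\ep,V(\m))$, for $\m$ of content $\beta$.

\begin{prop}\label{dprop}
\begin{enumerate}
\item If $d_\ep(\m)\neq0$, then $\m$ is admissible.
\item We have $d_\ep(\m)=d_\ep(\m^\uparrow)$.
\item If $I=\frac12+\Z$ and $\m$ is symmetric with no symmetric segment, then $d_-(\m)\neq0$.
\end{enumerate}
\end{prop}

\begin{proof}
For a $\Gamma$-stable open set $U\subset E$, put
$$A_U=\bigoplus_{\m,\n}\Ext_\Gamma^*(IC_\m|_U,IC_\n|_U),\qquad P_U(\m)=\Ext^*_{\Gamma^+}(\C_{E^+\cap U},IC_\m|_U),\qquad P_U=\bigoplus_\m P_U(\m).$$
The algebra $A_U$ is non-negatively graded, and its part of degree $0$ is spanned by the identities. We claim that, for every $U$ containing $\OO_\m$,
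\begin{equation}\label{top}
d_\ep(\m)=\dim\ P_U(\m)/(A_U^{>0}P_U)(\m).
\end{equation}
For $U=E$, this follows from Proposition \ref{model} by Morita equivalence.

Let $j_\n$ be the inclusion of $\OO_\n$. The complex $j_\n^!IC_\m$ has cohomology in a single parity, and $H^*_\Gamma(\OO_\n)$ is even. So this complex is a direct sum of shifted constant sheaves, placed in degrees at least $-\dim\OO_\n$. The contribution of $\OO_\n$ to $P_U(\m)$ is therefore a sum of shifts of $H^*_{\Gamma^+}(\OO_\n^+)$. It lies in degrees congruent to $\dim\OO_\m$ modulo $2$, and at least equal to
$$\delta(\n)=\dim\OO_\n-2\dim\OO_\n^+ .$$
Hence the long exact sequences attached to the stratification break into short ones, for $P_U$ and likewise for $A_U$.

Now remove from $U$ a closed orbit $\OO_\n$ with $\n\neq\m$. The restriction maps on $A_U$ and $P_U$ are onto. By the splitting of $j_\n^!IC_\m$, the kernel on $P_U(\m)$ is spanned by classes which factor through a shift of $j_{\n*}\C$, that is, of $IC_\n|_U$. So this kernel lies in $A_U^{>0}P_U$, and the right side of (\ref{top}) is unchanged. The claim follows.

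Let $U_\m$ be the union of the orbits whose closure contains $\OO_\m$. Then $P_{U_\m}(\m)$ is $H^*_{\Gamma^+}(\OO_\m^+)$, shifted so as to start in degree $\delta(\m)$. This proves the first part.

For the second part, let $I=\Z$. In the space attached to the content of $\m^\uparrow$, take for $U$ the set where $u:Y_{-1/2}\to Y_{1/2}$ is bijective. Contracting this arrow identifies the quotient stack of $U$ with $[E/\Gamma]$, and $\OO_{\m^\uparrow}$ with $\OO_\m$. It also identifies the quotient stack of the self-adjoint part of $U$ with $[E^+/\Gamma^+]$, the form on $Y_0=Y_{-1/2}$ being $(y,uy')$. The right sides of (\ref{top}) for $\m^\uparrow$ and $\m$ are thus the same.

For the third part, it is enough to show that $\delta(\n)\geq\delta(\m)$ for every admissible $\OO_\n\subset U_\m$. Indeed $P_{U_\m}$ then lies in degrees at least $\delta(\m)$, so the lowest class of $P_{U_\m}(\m)$ survives in (\ref{top}).

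Let $u\in\OO_\n^+$. Comparing the stabilizers of $u$ in $\Gamma$ and $\Gamma^+$, we see that $\delta(\n)$ is a constant minus the trace of adjunction on the graded commutant of $u$. Identify this commutant with the space of bilinear forms of degree $0$ for which $u$ is self-adjoint. Adjunction becomes $\ep$ times transposition. Decompose $Y$ into segments. Transposition exchanges the off-diagonal blocks, so only the forms on a single segment $[a,b]$ contribute to the trace. They make up a line of symmetric forms if $a\le0\le a+b$, and are zero otherwise.

So, for $\ep=-1$, we have $\delta(\n)=h(\n)+\text{const}$, where $h(\n)$ is the number of segments of $\n$ with $a\le0\le a+b$. As $\n$ is symmetric, the rank $\mathrm{rk}(\n)$ of $u:Y_{-1/2}\to Y_{1/2}$ is $2h(\n)$ minus the number of symmetric segments of $\n$. By semicontinuity of the rank,
$$2h(\n)\geq\mathrm{rk}(\n)\geq\mathrm{rk}(\m)=2h(\m).\qedhere$$
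\end{proof}

\section{Distinction of $L(\m)$ for arbitrary $\m$}\label{proofs}

\begin{proof}[Proof of Theorem \ref{A}]
By Corollary \ref{dual}, the system $(E_\ep)$ has a nonzero solution in $V(\m^\uparrow)$ if and only if $d_\ep(\m^\uparrow)\neq0$. If $\m$ has even length, the theorem follows from Proposition \ref{ident} and the second part of Proposition \ref{dprop}. This includes the case $I=\frac12+\Z$.

Suppose that $I=\Z$ and that $\m$ has odd length. Then $\m$, and hence $\m^\uparrow$, has an odd number of symmetric segments. If $\ep=-1$, then $L(\m)$ is not distinguished by Proposition \ref{ident}, and $d_-(\m^\uparrow)=0$ by Proposition \ref{dprop}.

If $\ep=1$, take $\Lambda$ as in Lemma \ref{long}, so that $\m+\Lambda$ has even length. Then $L(\m)$ is distinguished if and only if $d_+(\m^\uparrow+\Lambda^\uparrow)\neq0$. Lemma \ref{long}, applied on a half-integral line of sign $1$, shows that this is equivalent to $d_+(\m^\uparrow)\neq0$.
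\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
We may assume that $\m$ is symmetric, since $t$ commutes with $*$. If $\m$ has even length, apply Proposition \ref{ident} and Corollary \ref{dual}, recalling that a twist by an extension of $\eta$ changes the sign of the line. If the length is odd and $\ep=-1$, neither representation is distinguished. If the length is odd and $\ep=1$, Lemma \ref{long} reduces the claim to the even case.
\end{proof}

\section{Distinction of $L(\m)$ when the central segments have distinct ends}\label{comb}

We recall the rule for highest derivatives from \cite{J,Mi}. Let $\n$ be a multisegment and $c\in I$. List the segments of $\n$ which end at $c-1$ or $c$ by increasing beginning, putting those which end at $c$ first in case of a tie. Write an opening bracket for each end $c-1$ and a closing bracket for each end $c$, and match the brackets as usual. Call the unmatched ends $c$ \emph{free}, and let $k$ be their number.

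Then $k$ is the largest integer such that $V(\n)$ has a weight whose first $k$ coordinates equal $c$. Over the last factor $\HH_{n-k}$, all composition factors of the corresponding generalized eigenspace are isomorphic to $V(\n')$, where $\n'$ is obtained by deleting the free ends. Applying $*$ gives a mirror rule, for free beginnings and the last coordinates of weights.

\begin{LM}\label{comp}
Let $V$ be a finite dimensional $\HH_n$-module generated by a solution $v$ of $(E_\ep)$, and let $b\neq0$. If $V$ has a weight whose first $k$ coordinates equal $b$, then $v$ has a nonzero component in the generalized eigenspace $x_1=\dots=x_k=b$.
\end{LM}

\begin{proof}
As $W$ is transitive on $\{1,\dots,n\}$, the vector $v$ generates $V$ under $\HH_1\otimes\HH_{n-1}$. So the generalized eigenspace $V_b$ of $x_1$ for $b$ is generated under this algebra by the component $v_1$ of $v$. This settles the case $k=1$.

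In general, put $V_1=\sum_j\HH_{n-2}\,x_1^jv_1$, where $\HH_{n-2}$ is the middle subalgebra. The space $V_1$ is stable under $x_1$ and $x_n$, and $x_n$ has the single eigenvalue $-b$ on it. The module $V_b$ is a quotient of the one induced from $V_1$, whose weights are obtained from those of $V_1$ by moving the last coordinate to the left. Since $-b\neq b$, the space $V_1$ already has a weight whose first $k$ coordinates equal $b$. Each $x_1^jv_1$ solves $(E_\ep)$ for $\HH_{n-2}$, and we conclude by induction on $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
By Theorem \ref{A} and Corollary \ref{dual}, $L(\m)$ is distinguished if and only if $d_-(\tilde\m)\neq0$. The first two parts thus follow from Proposition \ref{dprop}. Symmetric segments are central, so the third part follows from the first two when $\ep=-1$.

Let $\ep=1$. Replacing $\m$ by $\m^\uparrow$, we may assume that $I=\frac12+\Z$. Suppose that the central segments of $\m$ have distinct ends, and that $V(\m)$ contains a nonzero solution $v$ of $(E_+)$. We show by induction on the length that $\n=\m^t$ has no symmetric segment.

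Let $b=-c$ be the smallest end in $\m$, and let $k$ be the number of segments which end at $b$. If $b\geq-\frac12$, all segments are central, so $k=1$. Let $\m'$ be obtained by deleting these $k$ ends, and then the $k$ beginnings equal to $c$. It is symmetric. Its central segments have distinct ends, because a central segment can acquire the new end $b-1$ only if $k=1$.

No segment of $\m$ ends at $b-1$ or begins at $c+1$, so the deleted ends and beginnings are free. By Lemma \ref{comp}, $v$ has a nonzero component in the generalized eigenspace $x_1=\dots=x_k=b$. This component lies in the generalized eigenspace where the last $k$ coordinates equal $c$, and it solves $(E_+)$ for the middle subalgebra $\HH_{n-2k}$. It therefore generates a quotient of $N_+$ all of whose composition factors are $V(\m')$. So $V(\m')$ contains a nonzero solution, and by induction $\n'=(\m')^t$ has no symmetric segment.

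As $\iota$ reverses weights, $\n'$ is obtained from $\n$ by deleting the free beginnings $-c$, and then the free ends $c$ of the resulting multisegment. Moreover $\n$ has $k$ free ends $c$. Suppose that $\n$ contains a symmetric segment. It must be $[-c,c]$, since the others are untouched, and its multiplicity $\mu$ is at least $2$ by the first part. As $\n=\n^*$, the number of copies of $[-c,c]$ with a free beginning equals the number of copies with a free end.

Assume first that some copy has a matched end. Then at least one copy survives the first deletion. The first copy in the list is matched with a segment beginning before $-c$, and the first deletion does not change such segments. So the first surviving copy is still matched, and $[-c,c]$ belongs to $\n'$. This is a contradiction.

Assume now that all copies have a free end. Then $k\geq2$, so $c\geq\frac32$. Every opening bracket of a segment beginning before $-c$ is matched before the copies of $[-c,c]$ are reached. Let $\lambda$ be the common multiplicity of $[-c,c-1]$ and $[-c+1,c]$ in $\n$. After the first deletion there is no copy of $[-c,c]$, there are at most $\lambda$ copies of $[-c,c-1]$, and these are followed in the list by at least $\lambda+\mu$ copies of $[-c+1,c]$. One of the latter has a free end. So $\n'$ contains the nonempty symmetric segment $[-c+1,c-1]$, which is again a contradiction.
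\end{proof}

As an example, take Leclerc's multisegment $\m=[1,2]+[-1,1]+[0]+[-2,-1]$ from \cite{Le}. The algorithm of \cite{MW} gives
$$(\m^\uparrow)^t=[\tfrac32,\tfrac52]+[\tfrac12,\tfrac32]+[\tfrac12]+[-\tfrac12]+[-\tfrac32,-\tfrac12]+[-\tfrac52,-\tfrac32].$$
By Theorem \ref{C}, $L(\m)$ is distinguished exactly when $\rho$ is.

Finally, here are two examples in the case left undecided by Theorem \ref{C}, both with $I=\Z$ and $\ep=-1$. The representation $L([0]+[0])=\rho\times\rho^*$ is distinguished by \cite{M1}. On the other hand $L([1]+[0]+[0]+[-1])$ is not, by Theorem \ref{B} and the first part of Theorem \ref{C}, since its Zelevinsky dual is $L([-1,1]+[0])$.

\end{document}
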